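\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{obs}[lemma]{Observation}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}

\title[On the Class of an Algebraically Coisotropic Subvariety]{On the Class of an Algebraically Coisotropic Subvariety in a Holomorphic Symplectic Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

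\begin{document}
\maketitle

\section{Introduction}

\begin{definition}
Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $2n$ with symplectic form $\sigma$, and let $0\le m\le n$. An irreducible subvariety $Z\subset X$ of dimension $n+m$ is \emph{coisotropic} if $\sigma$ has rank $2m$ on its smooth locus. It is \emph{algebraically coisotropic} if moreover $\sigma|_Z$ is the pull-back of a two-form by a dominant rational map $Z\dashrightarrow B$ with $\dim B=2m$. A rational Hodge class $z$ of degree $2n-2m$ is \emph{coisotropic} if $\sigma^{m+1}z=0$.
\end{definition}

The kernel of $\sigma$ on a coisotropic subvariety is its characteristic foliation, and the second condition says that the leaves are algebraic. The class of a coisotropic subvariety is clearly coisotropic.

Let $S_iX$ be the set of points of $X$ whose orbit under rational equivalence has dimension at least $i$. Voisin proved in \cite[Theorem 0.7]{V3} that a subvariety of codimension $i$ contained in $S_iX$ is algebraically coisotropic. As part of her approach to Beauville's splitting of the Chow ring, she conjectured the following (this is the second assertion of \cite[Conjecture 0.9]{V3}):

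\medskip
\noindent $(*)$ \emph{For every $i\le n$, the coisotropic classes of degree $2i$ are spanned by the classes of subvarieties of codimension $i$ contained in $S_iX$.}
\medskip

\noindent The introduction of \cite{V4} states a weaker form of the question, in which all algebraically coisotropic subvarieties are allowed.

For $i=1$ and $X$ of $K3^{[n]}$ or generalized Kummer type, $(*)$ follows from the existence of uniruled divisors, established by Charles, Mongardi and Pacienza in \cite{CMP} and by Mongardi and Pacienza in \cite{MP}. In higher codimension, subvarieties of $S_iX$ have been constructed by Voisin in \cite{V3}, by Lin in \cite{L1,L2}, by Knutsen, Lelli-Chiesa and Mongardi in \cite{KLM} and by Lehn and Pacienza in \cite{LP}. In the other direction, Hwang and Viehweg in \cite{HV} and Amerik and Campana in \cite{AC1,AC2} found obstructions to the algebraicity of the characteristic foliation. These concern smooth subvarieties, whereas $(*)$ allows arbitrary singularities.

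We show that $(*)$ is false, even in its weaker form. The reason is a constraint on the cohomology class which holds whatever the singularities are.

\begin{definition}
A Hodge class on $X$ is \emph{persistent} if it remains a Hodge class on every small deformation of $X$ on which the whole of $\NS(X)$ remains of type $(1,1)$.
\end{definition}

\begin{theorem}\label{main}
The class of an algebraically coisotropic subvariety of a projective irreducible holomorphic symplectic manifold is persistent.
\end{theorem}

For Lagrangian subvarieties this goes back to Voisin \cite{V1}, and in that case it holds for every coisotropic class. In intermediate codimension it does not.

\begin{theorem}\label{counter}
(i) Let $(X,\ell)$ be a polarized manifold of $K3^{[n]}$ type with $n\ge 6$, of generalized Kummer type with $n\ge 4$, or of type $OG6$ or $OG10$. There are arbitrarily small deformations of $(X,\ell)$ which carry a non-persistent coisotropic class. For the first two types they can be chosen of Picard number one.

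(ii) Let $E=\C/\Z[\sqrt{-1}]$ and let $F$ be an elliptic curve not isogenous to $E$. For $n\ge5$ the generalized Kummer variety $K_n(E\times F)$ contains a coisotropic subvariety of dimension $n+1$ whose class is not persistent.

None of these classes is a linear combination of classes of algebraically coisotropic subvarieties.
\end{theorem}

On generalized Kummer varieties, and on Hilbert schemes in a certain range, there is no further obstruction. Write $T=\NS(X)^\perp\subset H^2(X,\Q)$ for the transcendental part and $\tau=\dim T$.

\begin{theorem}\label{converse}
Let $n\ge2$. Let $X$ be either $K_n(S)$ for an abelian surface $S$, or $S^{[n]}$ for a projective $K3$ surface $S$. In the second case assume $n<\binom{\tau+2}{2}$. Then for every $i\le n$ the classes of subvarieties of codimension $i$ contained in $S_iX$ span exactly the space of persistent coisotropic classes of degree $2i$.
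\end{theorem}

\begin{corollary}\label{decide}
For $X$ as in Theorem \ref{converse}, $(*)$ fails if and only if the following three conditions hold: $\tau\ge3$; the Hodge structure $T$ has a non-scalar endomorphism; and $n\ge4$ in the Kummer case, $n\ge6$ in the Hilbert scheme case.
\end{corollary}

For instance, if $S$ has Picard number one, then $(*)$ holds for all $K_n(S)$, and for $S^{[n]}$ with $n\le252$. Beyond the bound of Theorem \ref{converse}, Hilbert schemes carry persistent classes built from the determinant of $T$, and we do not know how to represent these. Our counterexamples do not affect the first assertion of \cite[Conjecture 0.9]{V3}, which concerns Chow groups, nor the conjecture that $\dim S_iX=2n-i$.

Section 2 proves Theorem \ref{main} with the help of the Lie algebra of Looijenga--Lunts and Verbitsky. Section 3 finds the classes of Theorem \ref{counter}, mostly on the strata of the Hilbert--Chow morphism. In Section 4 we list the persistent classes by classical invariant theory and represent them by cycles. Cohomology, N\'eron--Severi and Chow groups have rational coefficients, which we extend to $\C$ when decomposing representations.

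\section{Lefschetz operators and the class of $Z$}

Let $q$ be the Beauville--Bogomolov form. Extend it to $\widetilde H=\Q e\oplus H^2(X)\oplus\Q f$, where $e,f$ are isotropic, orthogonal to $H^2(X)$, and $q(e,f)=-1$. For $a\in H^2(X)$ define $L_a,\Lambda_a\in\so(\widetilde H)$ by
$$L_ae=a,\quad L_ab=q(a,b)f,\quad L_af=0,\qquad
\Lambda_af=2a,\quad \Lambda_ab=2q(a,b)e,\quad \Lambda_ae=0,$$
where $b\in H^2(X)$. Let $h$ act by $-2,0,2$ on the three summands. Then
\begin{equation}\label{bracket}
[L_a,\Lambda_b]=q(a,b)h+R_{ab},
\end{equation}
where $R_{ab}\in\so(H^2(X))$ is the map $c\mapsto 2q(b,c)a-2q(a,c)b$.

By the theorem of Looijenga--Lunts \cite{LL} and Verbitsky \cite{Ve} (see also \cite[Section 2]{GKLR}), $\so(\widetilde H)$ acts on $H^*(X)$, compatibly with parallel transport. The element $L_a$ acts by cup product with $a$, the element $h$ acts on $H^j(X)$ by $j-2n$, and $R_{\sigma\bar\sigma}$ acts on $H^{k,l}(X)$ by $q(\sigma,\bar\sigma)(k-l)$. The same holds for a $K3$ or abelian surface, with $\widetilde H$ the even cohomology and $e=1$.

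A rational class orthogonal to $\sigma$ lies in $\NS(X)$, whence the following

\begin{obs}\label{minimal}
A rational subspace of $H^2(X)$ whose complexification contains $\sigma$ or $\bar\sigma$ contains $T$.
\end{obs}

Put $V=\Q e\oplus T\oplus\Q f$. The Lie algebra $\so(V)$ is semisimple, and is spanned by $h$, $\so(T)$ and the $L_t,\Lambda_t$ with $t\in T$. In any finite-dimensional $\so(V)$-module we set
$$P_m=\{z:\ hz=-2mz,\ \Lambda_tz=0\text{ for all }t\in T\}.$$
This is an $\so(T)$-module, and $I_m\subset P_m$ denotes its subspace of invariants. Unless stated otherwise, the module is $H^*(X)$.

\begin{lemma}\label{translate}
(i) A Hodge class is persistent if and only if it is killed by $\so(T)$.

(ii) The coisotropic classes of degree $2n-2m$ are the Hodge classes in $P_m$. In particular the persistent ones form the space $I_m$.
\end{lemma}

\begin{proof}
(i) By the local Torelli theorem, the periods $\sigma'=a+\sqrt{-1}\,b$ of the deformations in question fill a neighbourhood of $\sigma$ in the quadric of $\mathbb P(T_\C)$. The planes $\langle a,b\rangle$ thus fill an open subset of the Grassmannian of $T_{\mathbb R}$, and the corresponding $R_{ab}$ span $\so(T_{\mathbb R})$. The class remains Hodge at $\sigma'$ exactly when it is killed by $R_{\sigma'\bar\sigma'}=-2\sqrt{-1}\,R_{ab}$.

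(ii) By (\ref{bracket}), $L_\sigma$ and $\Lambda_{\bar\sigma}/2q(\sigma,\bar\sigma)$ belong to an $\mathfrak{sl}_2$-triple whose Cartan element acts on $H^{k,l}$ by $k-n$. A Hodge class $z$ of degree $2n-2m$ has weight $-m$ for it, so $L_\sigma^{m+1}z=0$ if and only if $\Lambda_{\bar\sigma}z=0$. Now apply Observation \ref{minimal} to the kernel of $a\mapsto\Lambda_az$.
\end{proof}

The algebraicity of the leaves enters through the next lemma.

\begin{lemma}\label{line}
If $Z$ is algebraically coisotropic of dimension $n+m$, then all the classes $t_1\cdots t_{2m}[Z]$ with $t_j\in T$ lie on one line.
\end{lemma}

\begin{proof}
Choose smooth projective models $\widetilde Z$ and $B$ with morphisms $j:\widetilde Z\to X$ and $\phi:\widetilde Z\to B$, so that $j^*\sigma=\phi^*\sigma_B$. The form $\sigma_B$ is holomorphic, because up to a constant it is the trace of the restriction of $j^*\sigma$ to a smooth multisection of $\phi$. By Observation \ref{minimal}, the space $\{a\in H^2(X): j^*a\in\phi^*H^2(B)\}$ contains $T$. Since $\dim B=2m$, our classes are multiples of $j_*\phi^*[\mathrm{pt}]$.
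\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class $z=[Z]$ is a non-zero element of $P_m$. If $m=0$, then $\sigma z=0$, so $L_tz=0$ for all $t\in T$, and (\ref{bracket}) shows that $\so(T)$ kills $z$.

Suppose $m\ge1$, and let $a,b$ be distinct members of an orthogonal basis of $T$. By (\ref{bracket}) we have $\Lambda_aL_bz=R_{ab}z$, and $\Lambda_aL_aw=2m\,q(a,a)w$ for every $w\in P_m$. Taking $w=R_{ab}z$, we see that $\Lambda_a$ kills
$$u=2m\,q(a,a)L_bz-L_aR_{ab}z.$$
Thus $u$ is primitive of weight $2-2m$ for the $\mathfrak{sl}_2$-triple $(L_a,h,\Lambda_a/q(a,a))$. Hence $L_a^{2m-1}u=0$, that is,
$$L_a^{2m}R_{ab}z=2m\,q(a,a)L_a^{2m-1}L_bz.$$
The operator $L_a^{2m}$ is injective on $H^{2n-2m}(X)$. So $L_a^{2m}z$ spans the line of Lemma \ref{line}, the right-hand side is a multiple of it, and $R_{ab}z\in\Q z$.

The line $\Q z$ is therefore stable under $\so(T)$. If $\tau\ge3$, this Lie algebra is semisimple and acts trivially on any stable line. If $\tau=2$, it is spanned over $\C$ by $R_{\sigma\bar\sigma}$, which kills $z$. We conclude by Lemma \ref{translate}(i).
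\end{proof}

\section{Geometry of the Hilbert--Chow strata}

Let $S$ be a projective $K3$ surface, $X=S^{[n]}$ and $N=n$; or let $S$ be an abelian surface, $X=K_n(S)\subset S^{[n+1]}$ and $N=n+1$. Denote by $\pi:X\to\overline X\subset S^{(N)}$ the Hilbert--Chow morphism. The space $H^2(X)$ is the orthogonal sum of $H^2(S)$ and the line of the exceptional divisor. So $T\subset H^2(S)$, and with $H=H^{\mathrm{ev}}(S)=V\oplus\NS(S)$ we have
$$\so(V)\subset\g:=\so(H)\subset\so(\widetilde H).$$

For a partition $\nu=(k_1,\dots,k_r)$ of $N$, put $Y_\nu=S^r$ in the $K3$ case and $Y_\nu=\{x\in S^r:\sum k_jx_j=0\}$ in the abelian case. Write $\dim Y_\nu=2s$. Sending $x$ to the cycle with multiplicity $k_j$ at $x_j$ defines a finite map $Y_\nu\to\overline X$. The fibers of $\pi$ over its image have dimension at least $n-s$. When the $x_j$ are distinct, the fiber is irreducible of dimension $n-s$ by \cite{Br}. Let $\Gamma_\nu$ be the closure of the part of $Y_\nu\times_{\overline X}X$ where the $x_j$ are distinct, and let
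$$\gamma_\nu:H^j(Y_\nu)\to H^{j+2n-2s}(X)$$
be the map which it induces. This map is invariant under the group $\fS_\nu$ of permutations of equal parts. The decomposition theorem for $\pi$ (\cite{GS}, \cite{dCM}; see also \cite{Xu} for the Kummer case) states that the $\gamma_\nu$ give an isomorphism
\begin{equation}\label{decomp}
\bigoplus_\nu H^*(Y_\nu)^{\fS_\nu}\simeq H^*(X).
\end{equation}

Given positive integers $d_1,\dots,d_s$, called weights, we let $\g$ act on $H^*(S^s)$ in such a way that $L_a$ is multiplication by $a_d=\sum d_l\,\mathrm{pr}_l^*a$. This is the diagonal action on $H^*(S)^{\otimes s}$, conjugated by $\bigotimes d_l^{h/2}$. We use this conjugation to identify the two modules.

In the $K3$ case $Y_\nu$ is $S^s$ with weights $k_j$. In the abelian case, its identity component is $S\otimes M$, where $M=\{u\in\Z^r:\sum k_ju_j=0\}$. Choose $u^{1},\dots,u^{s}\in M$ forming an orthogonal basis of $M_\Q$ for the form $\sum k_ju_j^2$, and let $d_1,\dots,d_s$ be their squares. Every component of $Y_\nu$ is the image of a finite \'etale map
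$$\iota:S^s\to Y_\nu,\qquad y\mapsto p+\textstyle\sum y_l\otimes u^{l},$$
with $p$ a torsion point, and $\iota$ pulls $\sum k_j\mathrm{pr}_j^*a$ back to $a_d$. We call these maps \emph{charts}; in the $K3$ case the only chart is the identity. In both cases $H^*(Y_\nu)$ becomes a $\g$-module on which $L_a$ is multiplication by $\sum k_j\mathrm{pr}_j^*a$.

\begin{lemma}\label{equivariant}
The maps $\gamma_\nu$, the maps $\iota_*$ and the action of $\fS_\nu$ commute with $\g$.
\end{lemma}

\begin{proof}
They commute with $h$, and with every $L_a$ by the projection formula. A linear map between finite-dimensional $\mathfrak{sl}_2$-modules which commutes with the Cartan and raising operators is equivariant. So they commute with $\Lambda_a$ whenever $q(a,a)\ne0$, and these operators together generate $\g$.
\end{proof}

This already gives the explicit example.

\begin{proof}[Proof of Theorem \ref{counter}(ii)]
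Let $S=E\times F$ and $\nu=(n-2,2,1)$. The parts are distinct, so $\gamma_\nu$ is injective by (\ref{decomp}). The first two coordinates $x_j=(u_j,v_j)$ identify $Y_\nu$ with $S\times S$. Consider the abelian threefold
$$W=\{u_2=\sqrt{-1}\,u_1\}\subset Y_\nu.$$
Let $Z\subset X$ be the closure of the set of subschemes having lengths $n-2,2,1$ at distinct points $x_1,x_2,x_3$ with $(x_1,x_2)\in W$. It is irreducible of dimension $3+(n-2)=n+1$. On a resolution of $Z$, the form $\sigma$ is cohomologous, hence equal, to the pull-back of a holomorphic two-form on $W$. Its rank is thus at most $2$, which is the least possible in dimension $n+1$. So $Z$ is coisotropic.

Each locus $\{x_j=x_k\}\subset Y_\nu$ is a finite union of translates of a surface $\{(ax,bx):x\in S\}$ with $a,b\in\Z$, and meets $W$ in dimension at most one. Over these loci the fibers of $\pi$ have dimension $n-1$, except over finitely many points where they have dimension $n$. Hence the preimage of $W$ in $\Gamma_\nu$ has only one component of dimension $n+1$, and $\gamma_\nu[W]$ is a positive multiple of $[Z]$.

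Now deform $E$ to a nearby curve $E'$ without complex multiplication. As $E$ and $F$ are not isogenous, $\NS(X)$ stays algebraic on $K_n(E'\times F)$. The class of the graph of $\sqrt{-1}$ is not Hodge on $E'\times E'$, so $[W]$ ceases to be Hodge. Since $\gamma_\nu$ is defined in families and is an injective morphism of Hodge structures, $[Z]$ ceases to be Hodge as well.
\end{proof}

For the rest of this section $X$ is any projective manifold of one of the types listed in Theorem \ref{counter}(i), with the bounds on $n$ given there. We write $\Sym^2_0T$ for the traceless part of $\Sym^2T$.

\begin{lemma}\label{modules}
(i) For the $K3^{[n]}$, Kummer and $OG6$ types, the $\so(T)$-module $P_1$ contains $\wedge^2T$.

(ii) For the $K3^{[n]}$ and $OG10$ types, $P_2$ contains $\Sym^2_0T$.
\end{lemma}

\begin{proof}
We may work over $\C$, because injectivity is a Zariski open condition on the space of equivariant maps, which is defined over $\Q$. There are two model cases. In $\wedge^3\widetilde H$, the vectors $e\wedge a\wedge b$ with $a,b\in T$ span a copy of $\wedge^2T$ inside $P_1$. The irreducible submodule of $\Sym^2(\wedge^2\widetilde H)$ of highest weight $(2,2,0,\dots)$ contains the vectors $(e\wedge a)^2$ with $a\in T_\C$ isotropic, and these span a copy of $\Sym^2_0T$ inside $P_2$. By \cite[Theorem 1.2]{GKLR}, the first module occurs in the cohomology of $OG6$ and the second in that of $OG10$.

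For the two infinite series, note that the assertion only involves the representation of $\so(\widetilde H)$ and the non-degenerate proper subspace $T_\C\subset H^2(X,\C)$, up to conjugation by $\mathrm{Spin}(H^2(X,\C))$. By parallel transport and Witt's theorem we may take $X=S^{[n]}$ or $K_n(S)$ and replace $T_\C$ by a subspace of $H^2(S,\C)$. It is then enough to find the model modules, with $H$ in place of $\widetilde H$, in (\ref{decomp}).

For $S^{[n]}$, the partition $(n-3,2,1)$ contributes $H^{\otimes3}\supset\wedge^3H$. The contribution of $(n-4,2,1,1)$ contains $\Sym^2H\otimes\Sym^2H$, which has a component of highest weight $(2,2,0,\dots)$.

For $K_n(S)$ take $\nu=(n-2,1,1,1)$, so that $\fS_\nu=\fS_3$ and $Y_\nu=S\otimes M$. The actions of $\g$ and $\fS_3$ on $H^*(Y_\nu,\C)=\wedge^*(H^1(S)\otimes M_\C^*)$ depend only on the orthogonal representation $M_\C$ of $\fS_3$, which is the permutation representation. The invariants are therefore the graded symmetric cube of $H^*(S)$, and contain $H\otimes\wedge^2H^{\mathrm{odd}}(S)$. Here $\g_\C=\so_8$, and $H^{\mathrm{odd}}(S)$ is a half-spin representation, since it has dimension $8$ and $h$ acts on it by $\pm1$. Its exterior square is the adjoint representation $\wedge^2H$. Finally $H\otimes\wedge^2H\supset\wedge^3H$.
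\end{proof}

\begin{corollary}\label{exotic}
Suppose $\tau\ge3$. Then $X$ carries a non-persistent coisotropic class if Lemma \ref{modules}(i) applies and $T$ has a non-zero skew-adjoint Hodge endomorphism, or if Lemma \ref{modules}(ii) applies and $T$ has a non-scalar self-adjoint one.
\end{corollary}

\begin{proof}
The traceless part of the endomorphism is a non-zero element of $\wedge^2T$ or $\Sym^2_0T$ killed by $R_{\sigma\bar\sigma}$. Its image is a Hodge class in $P_1$ or $P_2$. For $\tau\ge3$ neither $\wedge^2T$ nor $\Sym^2_0T$ has non-zero invariants, so Lemma \ref{translate} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}(i)]
The real points of $SO(\ell^\perp)$ act transitively on the period domain of $(X,\ell)$. The rational points are dense among them and preserve the hypotheses of Corollary \ref{exotic}. By the local Torelli theorem it thus suffices to find one period in $\ell^\perp$ satisfying these hypotheses.

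For all four types $H^2(X)\simeq U^3\oplus J$, where $U$ is the hyperbolic plane and $J$ is negative definite (see \cite{Ra}). By Witt's theorem, $\ell^\perp\simeq U^2\oplus\langle-q(\ell,\ell)\rangle\oplus J$ over $\Q$. Identify $U^2$ with $H^1(E_1)\otimes H^1(E_2)$, where $E_1,E_2$ are elliptic curves with complex multiplication by $\sqrt{-1}$ and $\sqrt{-2}$. This defines a period with $T=U^2$. The endomorphism $\sqrt{-1}\otimes1$ is skew-adjoint, while $\sqrt{-1}\otimes\sqrt{-2}$ is self-adjoint and not scalar.

To obtain Picard number one for the first two types, recall that $J=E_8(-1)^2\oplus\langle-k\rangle$ with $k=2n-2$, or $J=\langle-k\rangle$ with $k=2n+2$. Put $D=k\,q(\ell,\ell)$. Over $\Q$ we have
\begin{gather*}
U^2\simeq\langle1,-1\rangle\otimes\langle1,D\rangle,\qquad
\langle-q(\ell,\ell),-k\rangle\simeq\langle-k\rangle\otimes\langle1,D\rangle,\\
E_8(-1)\simeq\langle-1\rangle^8\simeq\langle-1\rangle^4\otimes\langle1,D\rangle,
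\end{gather*}
the last because $D$ is a sum of four squares. So $\ell^\perp$ has a skew-adjoint endomorphism $\alpha$ with $\alpha^2=-D$. An eigenspace of $\alpha$ in $\ell^\perp_\C$ is isotropic, and the period domain meets it in a non-empty open set. A real vector orthogonal to this eigenspace is also orthogonal to the conjugate one, hence zero. A very general period in the eigenspace therefore has $T=\ell^\perp$, and $\alpha$ is a Hodge endomorphism for it.

The last assertion of Theorem \ref{counter} follows from Theorem \ref{main}.
\end{proof}

\section{Conclusion by invariant theory}

We return to $X=S^{[n]}$ or $K_n(S)$. By \cite[Theorem 0.7]{V3} and Theorem \ref{main}, the classes of $(n+m)$-dimensional subvarieties of $S_{n-m}X$ lie in $I_m$. To prove Theorem \ref{converse} we must show that they span it, and this can be done over $\C$.

For $x\in S$ define $\langle x\rangle\in\CH_0(S)$ to be $[x]$ in the $K3$ case and $\frac12([x]+[-x])-[0]$ in the abelian case. Given weights $d_l$, put $c(y)=\sum d_l\langle y_l\rangle$ for $y\in S^s$.

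\begin{definition}
An irreducible subvariety of $S^s$ of dimension $s+m$, where $0\le m\le s$, is \emph{admissible} if each of its points lies on a subvariety of $S^s$ of dimension $s-m$ on which $c$ is constant. The complex span of the classes of such subvarieties is denoted by $A_m\subset H^{2s-2m}(S^s,\C)$.
\end{definition}

A product of admissible subvarieties is admissible. In the abelian case we need the following instance of the generalized Bloch conjecture. As Vial does in \cite{Vi} for more general statements, we deduce it from a theorem of O'Sullivan.

\begin{lemma}\label{bloch}
Let $S$ be abelian, let $p_j:Y\to S$ be homomorphisms from an abelian variety, and let $a_j\in\Q$ satisfy $\sum a_jp_j^*\sigma=0$. Then $\sum a_j\langle p_j(y)\rangle=0$ for all $y\in Y$.
\end{lemma}

\begin{proof}
By \cite{OS}, the symmetrically distinguished cycles on an abelian variety form a subalgebra of the Chow ring which injects into cohomology and contains the symmetric divisors. These subalgebras are preserved by pull-back and push-forward along homomorphisms. In particular the combination of graphs
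$$\Theta=\sum a_j\left(\tfrac12\Gamma_{p_j}+\tfrac12\Gamma_{-p_j}-\Gamma_0\right)\in\CH^2(Y\times S)$$
is symmetrically distinguished, and so is $\theta=\Theta|_{Y\times0}$. The map $\Theta^*$ vanishes on $H^0(S)$ and $H^{\mathrm{odd}}(S)$, and on $T$ by Observation \ref{minimal}. So $\Theta$ is homologous, hence equal, to a cycle $\theta\times S+\sum D_i\times D_i'$ with symmetric $\Q$-divisors $D_i,D_i'$. Such a cycle restricts to zero on $y\times S$.
\end{proof}

\begin{lemma}\label{transfer}
Let $\iota:S^s\to Y_\nu$ be a chart and let $W\subset S^s$ be admissible of dimension $s+m$. Then $\gamma_\nu\iota_*[W]$ is a combination of classes of $(n+m)$-dimensional subvarieties of $S_{n-m}X$.
\end{lemma}

\begin{proof}
First, $c(y)$ determines the class $\sum k_j[x_j]\in\CH_0(S)$, where $x=\iota(y)$. This is clear in the $K3$ case. In the abelian case, Bloch \cite{Bl} shows that a Pontryagin product of three cycles of degree zero vanishes. Writing $[x]=\exp(\log[x])$, we see that $[x]-[-x]=2\log[x]$ is additive in $x$, and that $[x]$ does not change when a torsion point is added to $x$. Together with Lemma \ref{bloch} this gives $\sum k_j[x_j]=N[0]+c(y)$.

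Next we recall why the class in $\CH_0(X)$ of a subscheme with cycle $\sum_{j=1}^N[z_j]$ depends only on the class of this cycle in $\CH_0(S)$ (cf.\ \cite{MV}). By inclusion-exclusion, $\sum_{g\in\fS_N}[(z_{g(1)},\dots,z_{g(N)})]$ is a universal combination of exterior products of images of $\sum[z_j]$ under diagonal embeddings. So its class in $\CH_0(S^N)$ is determined. In the abelian case its class on the kernel of the sum map is determined too: the homomorphism $(z_j)\mapsto(Nz_j-\sum_k z_k)$ maps $S^N$ to this kernel and restricts on it to multiplication by $N$, which is bijective on $\CH_0$. Finally $\pi_*:\CH_0(X)\to\CH_0(\overline X)$ is an isomorphism, because $\pi$ resolves a finite quotient of a smooth variety.

The fibers of $\pi$ over the image of $Y_\nu$ have dimension at least $n-s$. Every point of $X$ lying over the image of $W$ thus has an orbit of dimension at least $(s-m)+(n-s)=n-m$. The class $\gamma_\nu\iota_*[W]$ is represented by an $(n+m)$-cycle supported on the closed set of these points.
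\end{proof}

By (\ref{decomp}), Lemma \ref{equivariant} and complete reducibility, the space $I_m$ of $X$ is spanned by the images under the maps $\gamma_\nu\iota_*$ of the corresponding spaces of the $S^s$. From now on $I_m$ refers to $H^*(S^s,\C)$, and we compare it with $A_m$.

Let $Q$ span the $\so(V)$-invariants of $V\otimes V$. Call a tensor in $H^{\otimes s}$ \emph{elementary of level $m$} if, up to a permutation of the factors, it is a product of $m$ copies of $e$, of classes in $\NS(S)$, and of copies of $Q$.

\begin{lemma}\label{elementary}
For any weights, the elementary tensors of level $m$ lie in $A_m$.
\end{lemma}

\begin{proof}
It suffices to treat the three kinds of factors, and $e$ is the class of $S$ itself. Suppose first that $S$ is a $K3$ surface. By the theorem of Bogomolov and Mumford (see \cite[Chapter 13]{Hu}), every ample linear system contains a sum of rational curves, and a general point of $S$ lies on a curve of geometric genus one. The first fact settles the case of $\NS(S)$.

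For $Q$ we use a construction of Voisin \cite{V2}. Fix an ample sum of rational curves $D$. All its points have the same class $o\in\CH_0(S)$. If $C\to S$ is a non-constant map from a curve of genus one, choose the origin of $C$ over $D$. For $x\in C$ there is $y\in C$ with $d_1x+d_2y=0$, and the images of these points satisfy $d_1[x]+d_2[y]=(d_1+d_2)o$. This equation defines a countable union of closed subvarieties of $S\times S$. It therefore holds on some surface $R$ dominating the first factor, and $R$ is admissible.

By Mumford's theorem \cite{Mu}, $\sigma_d$ vanishes on $R$. Hence $L_t[R]=0$ for all $t\in T$. As $h[R]=0$, the class $[R]$ is $\so(V)$-invariant, so it lies in $\C Q\oplus\NS(S)_\C^{\otimes2}$. The coefficient of $Q$ is non-zero because $R\cdot(\mathrm{pt}\times S)>0$. Thus $Q\in A_0$.

If $S$ is abelian, construct the rational curves and the surface $R$ on its Kummer surface. Map them to $S/{\pm1}$ and $(S/{\pm1})^2$, and take full preimages in $S$ and $S^2$. The function $c$ is constant on these preimages. The curves span $\NS(S)$, the surface has its class in $H\otimes H$, and the previous paragraph applies unchanged.
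\end{proof}

\begin{lemma}\label{weyl}
Every $z\in I_m\cap H_\C^{\otimes s}$ is a combination of elementary tensors of level $m$ and of tensors which are alternating in some $\tau+1$ of the factors.
\end{lemma}

\begin{proof}
The parabolic subalgebra of $\so(V)$ spanned by $h$, $\so(T)$ and the $\Lambda_t$ acts by the same character on $z$ and on $e^{\otimes m}\in V^{\otimes m}$. If $z\neq0$, both are therefore lowest weight vectors of the same weight, and some equivariant map $V_\C^{\otimes m}\to H_\C^{\otimes s}$ sends $e^{\otimes m}$ to $z$. By the first fundamental theorem \cite{W}, the $SO(V)$-invariant tensors on $V$ are spanned by products of copies of $Q$ and at most one determinant, which is alternating in $\tau+2$ factors. To obtain $z$, we contract $m$ factors of such products with $e$ and insert classes from $\NS(S)$. Contracting $Q$ once gives $e$. Contracting $Q$ or the determinant twice gives zero.
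\end{proof}

\medskip
\noindent{\it End of proof of Theorem \ref{converse} for Hilbert schemes.}
Since $n<1+2+\dots+(\tau+1)$, any $\tau+1$ parts of a partition $\nu$ of $n$ include two equal ones. The map $\gamma_\nu$ is invariant under their transposition, so it kills the alternating tensors of Lemma \ref{weyl}. Lemmas \ref{elementary} and \ref{transfer} take care of the elementary ones. \qed
\medskip

In the abelian case the odd cohomology also contributes. The additional cycles come from isogenies.

\begin{proposition}\label{abelian}
If $S$ is abelian, then $I_m\subset A_m$ for all $s$, $m$ and all weights.
\end{proposition}

\begin{proof}
We may assume $s\ge1$ and $m\le s$. Let $G$ be the algebraic group over $\Q$ of those automorphisms of $H^1(S^s)$ which fix $t_d\in\wedge^2H^1(S^s)$ for every $t\in T$. Its action on $H^*(S^s)$ commutes with $\so(V)$, as in Lemma \ref{equivariant}.

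An element $g\in G(\Q)$ fixes the symplectic form $\sigma_d$, so it preserves $H^{1,0}$. Hence $kg=\psi^*$ for a positive integer $k$ and an isogeny $\psi$ of $S^s$. Lemma \ref{bloch} gives $c\circ\psi=k^2c$, so the components of the preimage under $\psi$ of an admissible subvariety are admissible. Thus $A_m$ is stable under the Zariski closure of $G(\Q)$. This closure contains the identity component of $G$, because connected linear groups over $\Q$ are unirational. It also contains the orthogonal group $O_s$ defined by the weights, acting on the second factor of $H^1(S^s)=H^1(S)\otimes\Q^s$, because both components of $O_s$ have rational points.

We shall use skew Howe duality \cite{Ho} in two cases: $Sp_{2s}$ acting on $\wedge^*(\C^2\otimes\C^{2s})$, and $O_s$ acting on $\wedge^*(\C^4\otimes\C^s)$. It states that the multiplications and contractions by invariant elements of degree two generate a Lie algebra $\mathfrak{sp}_4$, respectively $\so_8$, and that the multiplicity space of each irreducible representation of this Lie algebra which occurs is irreducible under the group. Recall that on a torus the operators $\Lambda_a$ are contractions. We distinguish three cases according to the Picard number $\rho=6-\tau$ of $S$.

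Suppose $\rho=4$, so that $T_\C=\langle\sigma,\bar\sigma\rangle$. Then $I_m$ is the tensor product of the primitive parts of $\wedge^{s-m}H^{1,0}(S^s)$ and $\wedge^{s-m}H^{0,1}(S^s)$. It is irreducible under $Sp_{2s}\times Sp_{2s}\subset G(\C)$. It contains a non-zero elementary tensor, so $I_m\subset A_m$.

Suppose $\rho=3$. The group $SL(H^1(S,\C))$ surjects onto $SO(H^2(S,\C))$. By Witt's theorem we can therefore write $H^1(S,\C)=U_1\otimes U_2$ with $\dim U_j=2$ and $T_\C=\Sym^2U_1\otimes\wedge^2U_2$. The group $G(\C)$ contains a group $Sp_{2s}$ acting on $U_2^{\oplus s}$, whose invariants of degree two are the $t_d$. The dual Lie algebra $\mathfrak{sp}_4$ is thus $\so(V_\C)$, and $I_m$ is the multiplicity space of the representation generated by $e^{\otimes m}$. So $I_m$ is again irreducible, and we conclude as before.

Suppose $\rho\le2$. The Lie algebra dual to $O_s$ is $\g_\C=\so_8$, so
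$$H^*(S^s,\C)=\bigoplus_\lambda V_\lambda\otimes W_\lambda,\qquad I_m=\bigoplus_\lambda I_m(V_\lambda)\otimes W_\lambda.$$
Here $V_\lambda$ is the irreducible $\g$-module of highest weight $\lambda=(\lambda_1,\dots,\lambda_4)$, in coordinates for which $H=V_{(1,0,0,0)}$, and $W_\lambda$ is irreducible under $O_s$. Fix a summand with $I_m(V_\lambda)\ne0$. As $A_m$ is stable under $O_s$, it suffices to find one embedding of $V_\lambda$ in $H^*(S^s,\C)$ which takes $I_m(V_\lambda)$ into $A_m$.

The restriction of $V_\lambda$ to $\so(V_\C)=\so_{8-\rho}$ contains the module of highest weight $(m,0,0)$. The interlacing rule for $\so_8\supset\so_7\supset\so_6$ then shows that the $\lambda_j$ are integers and $\lambda_4=0$. The weights of $H^*(S)$ are the vectors $\pm\varepsilon_j$ and those vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ whose number of minus signs has a given parity. For one choice of sign, the linear form $x_1+x_2+x_3\pm x_4$ takes only the values $\pm1$ on them. Since $\lambda$ is a sum of $s$ such weights, $s-|\lambda|$ is even and non-negative, where $|\lambda|=\lambda_1+\lambda_2+\lambda_3$.

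Realize $V_\lambda$ inside the Schur module of shape $\lambda$ in $H_\C^{\otimes|\lambda|}$, and write $v\in I_m(V_\lambda)$ as in Lemma \ref{weyl}. The central idempotent of $\C[\fS_{|\lambda|}]$ attached to $\lambda$ fixes $v$ and preserves the span of the elementary tensors. It kills the alternating ones, because $\lambda$ has at most three rows and $\tau+1\ge5$. So $v$ is a combination of elementary tensors of level $m$. Now embed $H^{\otimes|\lambda|}$ in $H^{\otimes s}$ by tensoring with $(s-|\lambda|)/2$ copies of the $\g$-invariant element of $H\otimes H$, which lies in $\C Q\oplus\NS(S)_\C^{\otimes2}$. By Lemma \ref{elementary}, this is the required embedding.
\end{proof}

Proposition \ref{abelian} and Lemma \ref{transfer} prove Theorem \ref{converse} for generalized Kummer varieties.

\begin{proof}[Proof of Corollary \ref{decide}]
By Theorem \ref{converse} and Lemma \ref{translate}, $(*)$ holds if and only if $\so(T)$ kills all Hodge classes in the spaces $P_m\subset H^*(X)$. This is the case when $\tau=2$. It is also the case when $T$ has only scalar endomorphisms, since its Hodge group is then $SO(T)$ by Zarhin's theorem \cite{Za}.

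Suppose next that $\tau\ge3$ and $n$ is below the stated bound. In a partition of $n\le5$, all parts but at most one are equal. So by (\ref{decomp}), $H^*(S^{[n]})$ embeds in a sum of modules $H\otimes\Sym^jH$. For $K_n(S)$ with $n\le3$, the even cohomology is a sum of submodules of $\Sym^n\widetilde H$, $\wedge^2\widetilde H$, $\widetilde H$ and $\Q$, by \cite[Section 3]{GKLR}. In both cases each irreducible $\so(V)$-constituent of the even cohomology lies in some $\Sym^jV$ or $V\otimes\Sym^jV$, so its highest weight is $(m,0,\dots)$ or $(m,1,0,\dots)$. Each $P_m$ is then a sum of trivial $\so(T)$-modules and copies of $T$. As $T$ contains no non-zero Hodge class, $(*)$ holds.

Suppose finally that all three conditions hold. A non-scalar Hodge endomorphism has a non-zero skew-adjoint part or a non-scalar self-adjoint part, so for Hilbert schemes Corollary \ref{exotic} shows that $(*)$ fails. In general, the endomorphisms of $T$ form a totally real or CM field, on which the adjoint is complex conjugation \cite{Za}. In the totally real case $T$ has dimension at least three over this field \cite[Lemma 3.2]{vG}. For $K_n(S)$ we have $\tau\le5$, so the field is CM and contains non-zero skew-adjoint elements. Corollary \ref{exotic} applies again.
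\end{proof}

\begin{thebibliography}{GKLR}

\bibitem[AC1]{AC1} E. Amerik, F. Campana, Characteristic foliation on non-uniruled smooth divisors on hyperk\"ahler manifolds, J. London Math. Soc. 95 (2017).

\bibitem[AC2]{AC2} E. Amerik, F. Campana, On algebraically coisotropic submanifolds of holomorphic symplectic manifolds, arXiv:2205.07958.

\bibitem[Bl]{Bl} S. Bloch, Some elementary theorems about algebraic cycles on abelian varieties, Invent. Math. 37 (1976).

\bibitem[Br]{Br} J. Brian\c{c}on, Description de $\mathrm{Hilb}^n\C\{x,y\}$, Invent. Math. 41 (1977).

\bibitem[CMP]{CMP} F. Charles, G. Mongardi, G. Pacienza, Families of rational curves on holomorphic symplectic varieties and applications to zero-cycles, arXiv:1907.10970.

\bibitem[dCM]{dCM} M. A. de Cataldo, L. Migliorini, The Chow motive of semismall resolutions, Math. Res. Lett. 11 (2004).

\bibitem[vG]{vG} B. van Geemen, Real multiplication on $K3$ surfaces and Kuga--Satake varieties, Michigan Math. J. 56 (2008).

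\bibitem[GS]{GS} L. G\"ottsche, W. Soergel, Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces, Math. Ann. 296 (1993).

\bibitem[GKLR]{GKLR} M. Green, Y.-J. Kim, R. Laza, C. Robles, The LLV decomposition of hyper-K\"ahler cohomology, arXiv:1906.03432.

\bibitem[Ho]{Ho} R. Howe, Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond, Israel Math. Conf. Proc. 8 (1995).

\bibitem[Hu]{Hu} D. Huybrechts, Lectures on $K3$ surfaces, Cambridge University Press, 2016.

\bibitem[HV]{HV} J.-M. Hwang, E. Viehweg, Characteristic foliation on a hypersurface of general type in a projective symplectic manifold, Compos. Math. 146 (2010).

\bibitem[KLM]{KLM} A. L. Knutsen, M. Lelli-Chiesa, G. Mongardi, Wall divisors and algebraically coisotropic subvarieties of irreducible holomorphic symplectic manifolds, Trans. Amer. Math. Soc. 371 (2019).

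\bibitem[LP]{LP} C. Lehn, G. Pacienza, Stability of coisotropic fibrations on holomorphic symplectic manifolds, arXiv:1512.08672.

\bibitem[L1]{L1} H.-Y. Lin, On the Chow group of zero-cycles of a generalized Kummer variety, arXiv:1507.05155.

\bibitem[L2]{L2} H.-Y. Lin, Lagrangian constant cycle subvarieties in Lagrangian fibrations, arXiv:1510.01437.

\bibitem[LL]{LL} E. Looijenga, V. Lunts, A Lie algebra attached to a projective variety, Invent. Math. 129 (1997).

\bibitem[MV]{MV} O. Martin, C. Vial, Effective zero-cycles and the Bloch--Beilinson filtration, arXiv:2208.10026.

\bibitem[MP]{MP} G. Mongardi, G. Pacienza, Regenerations and applications, arXiv:2310.18248.

\bibitem[Mu]{Mu} D. Mumford, Rational equivalence of $0$-cycles on surfaces, J. Math. Kyoto Univ. 9 (1969).

\bibitem[OS]{OS} P. O'Sullivan, Algebraic cycles on an abelian variety, J. Reine Angew. Math. 654 (2011).

\bibitem[Ra]{Ra} A. Rapagnetta, On the Beauville form of the known irreducible symplectic varieties, Math. Ann. 340 (2008).

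\bibitem[Ve]{Ve} M. Verbitsky, Cohomology of compact hyperk\"ahler manifolds and its applications, Geom. Funct. Anal. 6 (1996).

\bibitem[Vi]{Vi} C. Vial, Generic cycles, Lefschetz representations, and the generalized Hodge and Bloch conjectures for abelian varieties, arXiv:1803.00857.

\bibitem[V1]{V1} C. Voisin, Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes, in: Complex projective geometry, Cambridge University Press, 1992.

\bibitem[V2]{V2} C. Voisin, Intrinsic pseudo-volume forms and $K$-correspondences, in: The Fano Conference, Univ. Torino, 2004.

\bibitem[V3]{V3} C. Voisin, Remarks and questions on coisotropic subvarieties and $0$-cycles of hyper-K\"ahler varieties, in: $K3$ surfaces and their moduli, Progr. Math. 315 (2016); arXiv:1501.02984.

\bibitem[V4]{V4} C. Voisin, Triangle varieties and surface decomposition of hyper-K\"ahler manifolds, arXiv:1810.11848.

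\bibitem[W]{W} H. Weyl, The classical groups, Princeton University Press, 1939.

\bibitem[Xu]{Xu} Z. Xu, Algebraic cycles on a generalized Kummer variety, arXiv:1506.04297.

\bibitem[Za]{Za} Yu. Zarhin, Hodge groups of $K3$ surfaces, J. Reine Angew. Math. 341 (1983).

\end{thebibliography}

\end{document}
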